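\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\maF}{\mathcal F}
\newcommand{\maT}{\mathcal T}
\newcommand{\maB}{\mathcal B}
\newcommand{\maN}{\mathcal N}
\newcommand{\eps}{\epsilon}
\newcommand{\dL}{\dot\Lambda}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Decay of Coulomb eigenfunctions]{Broken rays and the exponential decay of Coulomb eigenfunctions in all directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe how an eigenfunction of an $N$-body Coulomb Hamiltonian decays in each direction of the configuration space. We assume only that its eigenvalue $E$ is not a threshold, so excited, embedded and fermionic states are allowed. We prove that the rate of exponential decay is a finite, Lipschitz function of the direction, and that each of its values is the action of a ray with finitely many breaks. The ray starts at the origin, conserves momentum along the collision planes, and moves with speeds $\sqrt{\lambda-E}$, where the $\lambda$ are eigenvalues of subsystems. This gives exponential lower bounds in every cone, shows that the directions of slowest decay fill whole collision planes, and yields an explicit formula for two-electron atoms.
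\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General introduction and motivation}
The bound states of $N$ charged particles in $\RR^3$ are the square integrable eigenfunctions of
\begin{equation}\label{eq.HN}
 H_N=-\sum_{j}\frac1{2m_j}\Delta_{x_j}+\sum_{j<k}\frac{b_{jk}}{|x_j-x_k|}.
\end{equation}
Here we remove the center of mass or, as for an atom, give one particle an infinite mass and fix it at the origin. For hydrogen, in suitable units, an eigenfunction of energy $E$ is $e^{-\sqrt{-E}\,|x|}$ times a function of polynomial growth. For $N\ge3$ the decay depends on the direction, because a part of the system may stay bound while the rest moves away.

The directions at infinity, together with the subsystems that stay together, form the boundary of the Georgescu--Vasy compactification. Ammann, Mougel and Nistor \cite{AMN} identified the two constructions of this space and proposed to study $H_N$ through the behavior of its kernels and eigenfunctions near the boundary. For an eigenfunction, the first thing to know there is its exponential rate. Good upper bounds have been known for a long time. As far as we know, lower bounds in an arbitrary direction were available only for positive ground states. This leaves out the excited states, and the ground states of all atoms with more than two electrons. The purpose of this paper is to describe the rate without any positivity.

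\subsection{The setting and the main result}
Let $X$ be the configuration space, with the Euclidean structure in which the kinetic energy is $-\Delta$. Let $\maF$ consist of $X$ and of all intersections of the subspaces $\{x_j=x_k\}$. We call the elements of $\maF$ \emph{planes}. For a plane $Y$ we write $x=x_Y+x^Y\in Y\oplus Y^\perp$, and $Y(x)$ denotes the smallest plane containing $x$. The point $x$ is \emph{regular} if $Y(x)=X$. The operator \eqref{eq.HN} becomes
\[
 H=-\Delta+V,\qquad V(x)=\sum_Z q_Z\,|x^Z|^{-1},\qquad q_Z\in\RR,
\]
where $Z$ runs over the planes of codimension three. The subsystem attached to $Y$ is $H^Y=-\Delta+V^Y$ on $L^2(Y^\perp)$, where $V^Y$ is the sum of the terms with $Z\supset Y$. In particular, $H^X=0$ on $\CC$. We put
\[
 \maT_Y=\{\text{eigenvalues of }H^Z:\ Z\in\maF,\ Z\supset Y\}.
\]
A \emph{threshold} is an element of some $\maT_Y$ with $Y\ne\{0\}$.

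Throughout the paper, $\psi\ne0$ is an eigenfunction of $H$ whose eigenvalue $E$ is not a threshold. Then $E<0$ by the virial theorem, and we put $\kappa=\sqrt{-E}$. The \emph{decay rate} of $\psi$ is the function
\begin{equation}\label{eq.f}
 f(x)=\sup\big\{a:\ \|\psi\|_{L^2(RO)}=O(e^{-aR})\text{ as }R\to\infty,\text{ for some open }O\ni x\big\}.
\end{equation}
It is lower semicontinuous and homogeneous of degree one, with values in $[0,\infty]$. For $|x|=1$, it is the supremum of the $a$ such that $e^{a|\cdot|}\psi$ is square integrable in some open cone containing $x$.

\begin{theorem}\label{thm.main}
\begin{enumerate}[\rm(i)]
\item The decay rate is finite, and $|f(x)-f(x')|\le\kappa|x-x'|$ for all $x,x'\in X$.
\item For every $x\ne0$ there are points $0=p_0,p_1,\dots,p_k=x$, with $p_j\ne p_{j-1}$, and energies $\lambda_1,\dots,\lambda_k>E$ such that
\begin{equation}\label{eq.main}
 f(x)=\sum_{j=1}^k\sqrt{\lambda_j-E}\ |p_j-p_{j-1}|.
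\end{equation}
Here $\lambda_j\in\maT_{Y_j}$, where $Y_j$ is the smallest plane containing $p_{j-1}$ and $p_j$. The vectors $\eta_j$ of length $\sqrt{\lambda_j-E}$ in the directions $p_j-p_{j-1}$ satisfy the conservation law $\eta_{j+1}-\eta_j\perp Y(p_j)$ for $0<j<k$.
\end{enumerate}
\end{theorem}

For the ground state, Agmon's distance is obtained by assigning to each plane $Y$ the lowest energy in $\maT_Y$ and minimizing the sum \eqref{eq.main} over all paths. The theorem says that an exact formula of this type holds for $\psi$ once higher energies and stationary paths are admitted. Higher energies do occur. For instance, a product of two hydrogenic states with energies $E_1$ and $E_2$ has $f=\sqrt{-E_1}\,|x_1|+\sqrt{-E_2}\,|x_2|$.

\subsection{Earlier results and the origin of the methods}
Anisotropic upper bounds are due to Deift, Hunziker, Simon and Vock \cite{DHSV} and to Agmon \cite{Ag}. Carmona and Simon \cite{CS} proved that Agmon's bound is exact for a positive ground state. For general eigenfunctions, Froese, Herbst, and M. and T. Hoffmann-Ostenhof \cite{FHHH} obtained lower bounds for averages over whole spheres. Froese and Herbst \cite{FH} showed that $E+(\min_{|x|=1}f)^2$ is a threshold. These results concern the slowest direction only. Directional rates for one-body operators were studied by Froese and Herbst \cite{FH2} and by Herbst and Skibsted \cite{HS}.

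Our starting point is that a Laplace transform in $|x|$ formally turns the eigenvalue equation into a wave equation, and $f$ into the arrival time of a wave front. The proofs use the dilation analyticity of Balslev and Combes \cite{BC}. Its combination with the Phragm\'en--Lindel\"of principle goes back to Simon \cite{Si}. Proposition \ref{prop.sub} is modeled on the microlocal form of Holmgren's theorem and on Kashiwara's ``watermelon'' theorem \cite[Theorems 8.5.6 and 9.6.6]{Ho}. The use of Gaussian transforms and of the maximum principle follows Sj\"ostrand \cite{Sj}. The induction over the planes in Section \ref{sec.prop} follows the scheme of Lebeau \cite{Le} and of Vasy \cite{Va}, whose theorem describes the oscillations at infinity of generalized eigenfunctions by broken rays. Theorem \ref{thm.main} may be viewed as a counterpart of that result for exponential decay.

\subsection{Contents of the paper and applications}
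Section \ref{sec.dil} collects facts on complex dilations, and Section \ref{sec.rays} treats the geometry of rays. In Section \ref{sec.wf} we attach to $\psi$ a wave front set and relate it to $f$. Section \ref{sec.loc}, the technical core of the paper, studies this set near a plane. Theorem \ref{thm.main} is proved in Section \ref{sec.prop}. The last section contains four applications.
\begin{enumerate}[(A)]
\item There is no open cone in which $\psi$ decays at a rate larger than $\kappa$, and $f$ solves the eikonal equation $|\nabla f|=\kappa$ at regular points.
\item On an open dense set, $f$ is locally one of countably many explicit semialgebraic functions.
\item The directions of slowest decay form a union of planes.
\item For a two-electron atom, $f$ is given by an explicit formula containing one quantum number.
\end{enumerate}

\section{Complex dilations}\label{sec.dil}

We first recall the published results on $H$ that will be needed. We then examine the decay of $\psi$ along complex rays. Norms without a subscript are $L^2$ norms. Hardy's inequality $\|V^Yu\|\le C\|\nabla u\|$ will be used without comment.

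\subsection{The spectra of the dilated subsystems}
Let $H^Y(\theta)=-e^{-2i\theta}\Delta+e^{-i\theta}V^Y$, with domain $H^2(Y^\perp)$.

\begin{proposition}\label{prop.known}
Let $Y\in\maF$ and $0<\theta<\pi/2$.
\begin{enumerate}[\rm(a)]
\item $\maT_Y$ is a closed, countable subset of $(-\infty,0]$ that contains no strictly decreasing sequence.
\item The spectrum of $H^Y(\theta)$ lies in the closed lower half-plane, and its real points form the set $\maT_Y$. Outside
\[
 \Sigma_Y(\theta)=\bigcup_{Z\supsetneq Y}\Big(\sigma\big(H^Z(\theta)\big)+e^{-2i\theta}[0,\infty)\Big)
\]
it consists of isolated eigenvalues. Such an eigenvalue persists when $\theta$ varies, as long as it stays outside $\Sigma_Y(\theta)$.
\item The map $z\mapsto\psi(z\,\cdot)$, $z>0$, extends to a holomorphic map from $\{\re z>0\}$ to $H^2(X)$.
\item $e^{a|x|}\psi\in L^2$ for some $a>0$, but not for all $a$.
\end{enumerate}
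\end{proposition}

For (a) see \cite{PSS,FH} and, for the last assertion, \cite{Pe}. For (b) and (c) see \cite{BC,Si} and \cite[Sections XIII.10--11]{RS}. For (d) see \cite{FH}. By (d), $f(x)\ge c_0|x|$ for some $c_0>0$, and $f$ is finite at some $x\ne0$. By (c),
\begin{equation}\label{eq.z}
 (-\Delta+zV-z^2E)\,\psi(z\,\cdot)=0,\qquad \re z>0.
\end{equation}

\begin{lemma}\label{lem.gap}
Let $\eps_j\downarrow0$ and $\mu_j\in\sigma(H^Y(\pi/2-\eps_j))$. If $\mu_j\to\lambda\in\RR$ and $\im\mu_j/\eps_j\to0$, then $\lambda\in\maT_Y$.
\end{lemma}

\begin{proof}
Suppose $\lambda\notin\maT_Y$, and let $Q_\eps(\rho)=\{|\re\mu-\lambda|<\rho,\ -\rho\eps<\im\mu\le0\}$. We show, by downward induction on $Z\supset Y$, that for some $\rho>0$ the set $Q_\eps(\rho)$ misses $\sigma(H^Z(\pi/2-\eps))$ for all $\eps\in(0,\pi/4]$. This is clear for $Z=X$.

Assume that it holds, with $2\rho$ in place of $\rho$, for all planes strictly containing $Z$. A point of $\Sigma_Z(\pi/2-\eps)$ has the form $\mu=\nu-te^{2i\eps}$, with $t\ge0$ and $\nu$ in the spectrum of the subsystem attached to such a plane. If $\mu\in Q_\eps(\rho)$, then $t\sin2\eps<\rho\eps$, since $\im\nu\le0$. Hence $t<\rho$ and $\nu\in Q_\eps(2\rho)$, which is excluded. Thus $Q_\eps(\rho)$ misses $\Sigma_Z(\pi/2-\eps)$. Since $Q_\eps(\rho)$ increases with $\eps$, an eigenvalue in $Q_\eps(\rho)$ persists up to $\eps=\pi/4$. But $\lambda\notin\sigma(H^Z(\pi/4))$, so there is no such eigenvalue when $\rho$ is small.
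\end{proof}

\subsection{The decay rate along complex rays}
For a bounded open set $O\subset X$ and $|\theta|<\pi/2$, let
\[
 h_O(\theta)=\limsup_{R\to\infty}R^{-1}\log\|\psi(Re^{i\theta}\,\cdot)\|_{L^2(O)}\in[-\infty,0].
\]
Thus $f(x)=\sup_{O\ni x}(-h_O(0))$.

\begin{lemma}\label{lem.ind}
We have $h_O(\theta)=h_O(0)\cos\theta$. If $\phi$ is continuous and $\phi\le f$ on a compact set $K$, then $\|e^{z\phi}\psi(z\,\cdot)\|_{L^2(K)}\le e^{o(|z|)}$ as $z\to\infty$, uniformly in closed subsectors of $\re z>0$.
\end{lemma}

\begin{proof}
The function $\log\|\psi(z\,\cdot)\|_{L^2(O)}$ is subharmonic, and it is bounded above for $|z|\ge1$ in each closed subsector. By the Phragm\'en--Lindel\"of theory \cite[Lecture 8]{Lv}, its indicator $h_O$ is trigonometrically convex, and the corresponding upper bounds are locally uniform in $\theta$. Trigonometric convexity means that $h_O(\theta)/\cos\theta$ is a convex function of $\tan\theta\in\RR$. Being bounded above, this function is constant. For the second assertion, fix $\gamma>0$ and cover $K$ by finitely many sets $O$ with $\phi\le\gamma-h_O(0)$ on $O\cap K$.
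\end{proof}

\section{Broken rays}\label{sec.rays}

It is convenient to define rays by conditions that are stable under limits. We shall see that they are nevertheless polygonal. Let $\Omega_Y=\{x:Y(x)\supset Y\}$. This set is open, and $Y(x)=Y$ exactly when $x\in Y\cap\Omega_Y$.

\begin{definition}
A \emph{ray} is a Lipschitz curve $x(t)$ in $X$ such that
\begin{enumerate}[(R1)]
\item for each plane $Y$, $x_Y(t)$ is affine on every interval on which $x(t)\in\Omega_Y$;
\item $E+|\dot x(t)|^2\in\maT_{Y(x(t))}$ for almost every $t$.
\end{enumerate}
For a Lipschitz curve satisfying (R1), the \emph{momentum} $\eta(t)$ is the derivative of $x_Y$ at $t$, where $Y=Y(x(t))$.
\end{definition}

The momentum is defined for every $t$. It equals $\dot x(t)$ almost everywhere, because the derivative of $x^Y$ vanishes almost everywhere on the set where $x^Y=0$. The speed of a ray is at most $\kappa$.

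\begin{lemma}\label{lem.virial}
Let $x(t)$ be a ray in $\Omega_Y$. Then $\frac12|x^Y|^2$ has the Lipschitz derivative $x^Y\cdot\eta$, and its second derivative is $|\eta^Y|^2$ almost everywhere.
\end{lemma}

\begin{proof}
Fix $t_0$ and let $Z=Y(x(t_0))\supset Y$. Near $t_0$ we have $\eta(t)_Z=\eta(t_0)$, and so
\[
 x^Y(t)\cdot\eta(t)=(x_Z-x_Y)(t)\cdot\eta(t_0)+x^Z(t)\cdot\eta(t).
\]
The first term is affine, with slope $|\eta(t_0)^Y|^2$. The second is at most $\kappa^2|t-t_0|$ in absolute value, and it is $o(t-t_0)$ for almost every $t_0$. Hence $x^Y\cdot\eta$ is Lipschitz, with the stated derivative. It equals $x^Y\cdot\dot x$ almost everywhere.
\end{proof}

\begin{lemma}\label{lem.limit}
A uniform limit of rays is a ray.
\end{lemma}

\begin{proof}
Let $x_j\to x$. Property (R1) passes to the limit, since $\Omega_Y$ is open. Suppose that $Y=Y(x(t_0))$ and $\lambda=E+|\eta(t_0)|^2\notin\maT_Y$. Near $t_0$, the vectors $(\eta_j)_Y$ are constant and tend to $\eta(t_0)$, while $E+|\eta_j|^2\in\maT_Y$ almost everywhere. So $|\eta_j^Y|^2\ge\frac12\operatorname{dist}(\lambda,\maT_Y)$ there for large $j$. By Lemma \ref{lem.virial}, $|x^Y|^2$ is strictly convex near $t_0$, so $t_0$ is an isolated zero of $x^Y$. There are only countably many such times $t_0$.
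\end{proof}

\begin{lemma}\label{lem.poly}
A ray on a compact interval consists of finitely many affine pieces.
\end{lemma}

\begin{proof}
By compactness and time reversal, it suffices to show that the ray is affine just after a given time $t_0$. Let $Y=Y(x(t_0))$ and $\rho=|x^Y|$. Since $\rho^2$ is convex near $t_0$, either $\rho=0$ just after $t_0$, and we are done by (R1), or $\rho>0$ there. In the second case
\begin{equation}\label{eq.rho}
 \rho\rho''=|\eta^Y|^2-\rho'^2\ge0.
\end{equation}
Let $\nu=\rho'(t_0+)\ge0$. Almost all values of $|\eta^Y|^2$ lie in a fixed translate of $\maT_Y$. By Proposition \ref{prop.known}(a), this set misses an interval $(\nu^2,\nu^2+2c)$. If $\rho'>\nu$ for all $t>t_0$, it follows that $\rho''\ge c/(\kappa(t-t_0))$ near $t_0$. This is impossible, since $\rho'$ is bounded. So $\rho'=\nu$ just after $t_0$. Then $|\dot x^Y|=\rho'$ by \eqref{eq.rho}, and $x^Y$ moves radially with constant speed.
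\end{proof}

\section{The wave front set of an eigenfunction}\label{sec.wf}

The different exponentials that make up $\psi$ hide one another in the real domain. In the imaginary domain they have the same size, and a Gaussian transform can separate them.

\subsection{Definition of the wave front set}
From now on,
\[
 0<\eps<\pi/4,\qquad \omega=e^{-i\eps},\qquad \theta=\pi/2-\eps,\qquad\text{so that }e^{i\theta}=i\omega.
\]
We write points of $X_\CC$ as $\zeta=x+i\eta$. The products $\zeta\cdot\zeta'$ and $\zeta^2$ are bilinear. For $R\ge1$ let
\[
 \maB_R(\zeta)=\omega^{\dim X}\int_X e^{-R(\omega x'-\zeta)^2/2}\,\psi(iR\omega x')\,dx'.
\]
The right-hand side is holomorphic in $\omega$ and unchanged when $\omega$ is multiplied by a positive number. Hence \emph{$\maB_R$ does not depend on $\eps$}. Completing the square gives
\begin{equation}\label{eq.kernel}
 \big|e^{-R(\omega x'-\zeta)^2/2}\big|=\exp\Big(R\Phi_\eps(\zeta)-\tfrac R2\cos(2\eps)\,|x'-x_\eps(\zeta)|^2\Big),
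\end{equation}
where, locally uniformly in $\zeta=x+i\eta$,
\begin{equation}\label{eq.Phi}
 x_\eps(\zeta)=x+O(\eps),\qquad \Phi_\eps(\zeta)=\Phi_0(\zeta)+\eps\,x\cdot\eta+O(\eps^2),\qquad\Phi_0(\zeta)=\tfrac12|\eta|^2.
\end{equation}
Thus $|\maB_R|\le C_\eps e^{R\Phi_\eps}$ for every $\eps$, and therefore, locally uniformly,
\begin{equation}\label{eq.upper}
 |\maB_R|\le e^{R(\Phi_0+o(1))}\qquad(R\to\infty).
\end{equation}

\begin{definition}
The \emph{wave front set} $\Lambda$ is the closed set of all $\zeta\in X_\CC$ that have no neighborhood on which $|\maB_R|\le Ce^{R(\Phi_0-\delta)}$ for some $C,\delta>0$ and all $R$. Its \emph{compression} is
\[
 \dL=\{(x,\eta_{Y(x)}):\ x+i\eta\in\Lambda,\ x\ne0\}.
\]
\end{definition}

\begin{lemma}\label{lem.out}
If $(x,\eta)\in\dL$, then $x\cdot\eta\ge f(x)$.
\end{lemma}

\begin{proof}
Let $\zeta=x+i\eta$ with $x\cdot\eta<a<f(x)$. By \eqref{eq.kernel} and Lemma \ref{lem.ind}, near $\zeta$ we have $|\maB_R|\le C_\eps e^{R\Phi_\eps}(e^{-aR\sin\eps}+e^{-cR})$, where $c>0$ is independent of small $\eps$. By \eqref{eq.Phi}, $\zeta\notin\Lambda$. Finally, $x\cdot\eta=x\cdot\eta_{Y(x)}$.
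\end{proof}

\subsection{Subgradients of the decay rate}
A vector $\eta_0$ is a \emph{proximal subgradient} of $f$ at $x_0$ if $f(x_0)<\infty$ and, for some $M$,
\[
 f(x)\ge f(x_0)+\eta_0\cdot(x-x_0)-M|x-x_0|^2\qquad\text{near }x_0.
\]
Then $x_0\cdot\eta_0=f(x_0)$ by homogeneity. Since $f\ge0$, we can increase $M$ so that the inequality holds on all of $X$.

\begin{proposition}\label{prop.sub}
If $\eta_0$ is a proximal subgradient of $f$ at $x_0$, then $x_0+i\eta_0\in\Lambda$.
\end{proposition}

\begin{proof}
Suppose not. Fix a small $\eps$, let $\sigma=-i\omega/2$, and put
\[
 F(z,x)=\exp\big(z\,\eta_0\cdot x-\sigma z|x-x_0|^2\big)\,\psi(zx).
\]
For $z=Re^{i\theta}$ we have $\sigma z=R\omega^2/2$ and $\re z=R\sin\eps$. Hence $\re(\sigma z)\ge M\re z+|z|/4$ in a narrow sector $\Sigma$ around this half-line. The function $\eta_0\cdot x-M|x-x_0|^2$ is at most $f$, and it is negative outside a compact set. So Lemma \ref{lem.ind} gives
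\begin{equation}\label{eq.F}
 \big\|e^{|z||x-x_0|^2/4}F(z,\cdot)\big\|\le e^{o(|z|)},\qquad z\in\Sigma.
\end{equation}
In particular, $\hat F(z,k)=\int F(z,x)e^{-ik\cdot x}dx$ is holomorphic in $z\in\Sigma$ and bounded by $e^{o(|z|)}$, uniformly in $k\in X$.

\emph{Step 1: low frequencies.} We have
\[
 \big|\hat F(Re^{i\theta},k)\big|=\big|e^{R(\zeta^2-\omega^2x_0^2)/2}\,\maB_R(\zeta)\big|,\qquad \zeta=\omega x_0+i\eta_0-\frac{ik}{R\omega}.
\]
As $\eps$ and $|k|/R$ tend to zero, $\zeta\to x_0+i\eta_0$ and $\re(\zeta^2-\omega^2x_0^2)/2\to-\Phi_0(x_0+i\eta_0)$. Hence, if $\eps$ is small, there is $\delta>0$ with
\begin{equation}\label{eq.low}
 |\hat F(Re^{i\theta},k)|\le Ce^{-\delta R}\qquad\text{for }|k|\le\delta R.
\end{equation}

\emph{Step 2: bounded frequencies.} Fix $A>0$ and let $L=\max(2,A/\delta)$. For $|k|\le AR$, consider $\hat F(\cdot,k)$ on the domain $\{z\in\Sigma:R/2<|z|<2LR\}$, slit along $[LR,2LR]e^{i\theta}$. The function is $O(e^{-\delta R})$ on the slit, by \eqref{eq.low}, and at most $e^{o(R)}$ everywhere. The harmonic measure of the slit at $Re^{i\theta}$ is positive and independent of $R$. By the two constants theorem, $|\hat F(Re^{i\theta},k)|\le Ce^{-cR}$ for $|k|\le AR$, where $c=c(A)>0$.

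\emph{Step 3: high frequencies.} Let $z=Re^{i\theta}$ and write $F=e^\Xi\psi(z\,\cdot)$. By \eqref{eq.z}, $-(\nabla-\nabla\Xi)^2F+zVF-z^2EF=0$, and $|\nabla\Xi|\le CR(1+|x-x_0|)$. Pairing the equation with $F$ and using \eqref{eq.F}, we obtain
\[
 \|\nabla F\|\le CR\,\|(1+|x-x_0|)F\|\le C_1R\,(\|F\|+e^{-R/8}).
\]
Take $A=2C_1$. The frequencies $|k|>AR$ then contribute at most $\frac12(\|F\|+e^{-R/8})$ to $\|F\|$. With Step 2, this gives $\|F\|\le Ce^{-c'R}$ for some $c'>0$.

It follows that $h_O(\theta)\le-f(x_0)\cos\theta-c'/2$ for a small ball $O$ around $x_0$. By Lemma \ref{lem.ind}, $-h_O(0)>f(x_0)$, which contradicts the definition of $f$.
\end{proof}

\section{The wave front set near a plane}\label{sec.loc}

In this section we fix $(y_0,\eta_0)\in\dL$ and put $Y=Y(y_0)$, $l=\dim Y$, $d=\dim Y^\perp$ and $\zeta_0=y_0+i\eta_0$. We also fix a small $r\in(0,1)$ and put $D=\{\zeta\in Y_\CC:|\zeta-\zeta_0|\le r\}$. The case $Y=X$ is allowed until Subsection \ref{ssec.conf}. Unless they carry the subscript $\eps$, the constants $c,C$ do not depend on $\eps$ or $R$.

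\subsection{The partial transform}
Write $V=V^Y+W$. The terms of $W$ correspond to planes $Z\not\supset Y$, and each projection $Y\to Z^\perp\simeq\RR^3$ is onto. So the functions $y\mapsto W(y+w)$, $w\in Y^\perp$, are uniformly square integrable on the unit balls of $Y$. If $r$ is small, those with $|w|\le3r$ are holomorphic and uniformly bounded in the complex ball $|y-y_0|\le4lr$.

For $y\in Y$, $w\in Y^\perp$ and $\zeta\in Y_\CC$, let
\[
 \Psi(y,w)=\psi\big(i\omega(Ry+w)\big),\qquad S[u](\zeta)=\omega^l\int_Ye^{-R(\omega y-\zeta)^2/2}u(y,\cdot)\,dy,
\]
and put $S=S[\Psi]$. Then $S(\zeta)\in H^2(Y^\perp)$ is holomorphic in $\zeta$ and in $\omega$. Multiplying $\omega$ by $t>0$ has the same effect on $S$ as replacing $w$ by $tw$. By \eqref{eq.kernel} and \eqref{eq.Phi}, there is a constant $L_0$ such that
\begin{equation}\label{eq.apriori}
 \|S(\zeta)\|_{H^1}\le C_\eps e^{R\Phi_\eps(\zeta)},\qquad \Phi_\eps\le\Phi_0+L_0\eps\quad\text{on }D.
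\end{equation}
Since $S[\partial_yu]=\omega\,\partial_\zeta S[u]$, equation \eqref{eq.z} becomes
\begin{equation}\label{eq.S}
 \big(R^{-2}\Delta_\zeta+H^Y(\theta)-E\big)S=-e^{-i\theta}R^{-1}S[W\Psi],
\end{equation}
where $W$ is evaluated at $y+w/R$.

For $b,k\in Y^\perp$, define the window $\Gamma_b(w)=\exp(-R\omega^2|w/R-b|^2/2)$ and the point $q=\zeta+\omega b+ik/\omega\in X_\CC$. Expanding the square in the definition of $\maB_R$ gives, for bounded $b$ and $k$,
\begin{equation}\label{eq.BS}
 e^{-R\Phi_0(q)}|\maB_R(q)|=R^{-d}e^{R(\eps\,b\cdot k+O(\eps^2)-\Phi_0(\zeta))}\Big|\int e^{ik\cdot w}\,\Gamma_bS(\zeta)\,dw\Big|.
\end{equation}
The integral is at most $CR^{d/2}(\|\Gamma_bS\|+e^{-R/4}\|S\|)$. We apply this at points $q$ approaching a point $\zeta_0+ik_0\in\Lambda$, where $k_0\in Y^\perp$. For each small $\eps$ we obtain a sequence $R\to\infty$, with points $\zeta_R\to\zeta_0$ and $|b_R|\le C\eps$, such that
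\begin{equation}\label{eq.start}
 \|\Gamma_{b_R}S(\zeta_R)\|\ge e^{R(\Phi_0(\zeta_R)-C\eps^2)}.
\end{equation}

The next lemma shows that $S$ almost solves the equation of the subsystem at a weighted maximum.

\begin{lemma}\label{lem.freeze}
There are $\eps_1,c,C>0$ with the following property. Let $\eps\le\eps_1$, let $\Phi$ be real with $\|\Phi-\Phi_0\|_{C^2(D)}\le\eps_1$, and let $\varrho\ge0$ be a function on $Y^\perp$ with $\varrho\Psi\in L^2$. Suppose that $e^{-R\Phi}\|\varrho S\|$ attains its maximum over $D$ at a point $\zeta_*$ with $|\zeta_*-\zeta_0|\le r/2$. Put $a=2\partial_\zeta\Phi(\zeta_*)$ and $\mu=E-a^2$. Then, for $R\ge C$,
\[
 \|\varrho\,(H^Y(\theta)-\mu)S(\zeta_*)\|\le CR^{-1/2}\|\varrho S(\zeta_*)\|+Ce^{R\Phi_\eps(\zeta_*)}\big\|(e^{-cR}+1_{|w|>3rR})\varrho\Psi\big\|.
\]
\end{lemma}

\begin{proof}
Let $A=\|\varrho S(\zeta_*)\|$. By maximality and Taylor's formula for $\Phi$,
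\begin{equation}\label{eq.tau}
 \|\varrho\,e^{-Ra\cdot\tau}S(\zeta_*+\tau)\|\le Ae^{R|\tau|^2},\qquad \tau\in Y_\CC,\ |\tau|\le r/2.
\end{equation}
Cauchy's estimates on the polydisc of radius $R^{-1/2}$ give $\|\varrho(R^{-2}\Delta_\zeta-a^2)S(\zeta_*)\|\le CR^{-1/2}A$. By \eqref{eq.S}, it remains to estimate $S[W\Psi](\zeta_*)$.

Put $y_*=\re\zeta_*$ and $\zeta_1=\zeta_*+a=y_*+O(\eps_1)$. We have
\[
 S\big[e^{R\tau\cdot(\omega y-\zeta_1)}\Psi\big](\zeta_*)=e^{R\tau^2/2-Ra\cdot\tau}S(\zeta_*+\tau).
\]
We use \eqref{eq.tau} and Cauchy's estimates on the polydisc of radius $(|\alpha|/R)^{1/2}$. If $c_1>0$ is small and $|\alpha|\le c_1R$, we obtain
\[
 \big\|\varrho\,S[(\omega y-\zeta_1)^\alpha\Psi](\zeta_*)\big\|\le A\big(e^{2l}\sqrt{|\alpha|/R}\,\big)^{|\alpha|}\le A\,(r/2)^{|\alpha|}.
\]
For $|w|\le3rR$, expand $W$ in powers of $\omega y-\zeta_1$. The coefficients depend on $w$ and are bounded by $Cr^{-|\alpha|}$. Let $W_n$ be the sum of the terms of degree less than $n=\lfloor c_1R\rfloor$. The last estimate shows that the weighted norm of $S[W_n\Psi](\zeta_*)$ over $|w|\le3rR$ is at most $CA$.

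If $|y-y_*|\le r/4$, then $|W-W_n|\le C2^{-n}$. If $|y-y_*|\ge r/4$, then
\[
 |W_n|\le(C|y-y_*|/r)^n\le e^{R|y-y_*|^2/8}
\]
for small $c_1$, while the kernel of $S$ is at most $e^{R\Phi_\eps(\zeta_*)-R|y-y_*|^2/4}$. So the product of the kernel and $W-W_n$ has norm at most $Ce^{R\Phi_\eps(\zeta_*)-cR}$ in $L^2(dy)$. For $|w|>3rR$, the product of the kernel and $W$ has norm at most $Ce^{R\Phi_\eps(\zeta_*)}$. The Cauchy--Schwarz inequality in $y$ completes the proof.
\end{proof}

\subsection{A maximum principle}
We now let $R\to\infty$ and then $\eps\to0$, in order to obtain a statement about $\Lambda$.

\begin{proposition}\label{prop.max}
Let $g$ be a smooth real function on $Y_\CC$, with $g(\zeta_0)=0$ and $g\le-L_0-1$ for $r/2\le|\zeta-\zeta_0|\le r$. Then there are $\zeta=y+i\eta\in D$ and $b,k\in Y^\perp$ such that
\[
 \zeta+b+ik\in\Lambda,\qquad |b|\le2r,\qquad |k|\le K,\qquad b\cdot k\le g(\zeta).
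\]
If $|b|<r$, then $\eta\cdot\partial_yg(\zeta)\ge0$, and equality implies $E+|\eta|^2\in\maT_Y$. The constant $K$ depends only on $H$, $E$ and an upper bound for $|\eta_0|$.
\end{proposition}

\begin{proof}
Choose a smooth $\beta\ge0$ on $Y^\perp$ that vanishes for $|b|\le r$ and is at least $L_0+1+\max_Dg$ for $|b|\ge3r/2$. Let $\eps$ be small and put $\Phi=\Phi_0-\eps g$. For $R$ in the sequence of \eqref{eq.start}, let $(\zeta_*,b_*)$ maximize
\[
 e^{-R(\Phi(\zeta)+\eps\beta(b))}\,\|\Gamma_bS(\zeta)\|,\qquad \zeta\in D,\ |b|\le2r.
\]
By \eqref{eq.start}, the maximum is at least $e^{-C\eps^2R}$ for large $R$. By \eqref{eq.apriori}, it follows that $|\zeta_*-\zeta_0|<r/2$ and $|b_*|<3r/2$.

Put $v=\Gamma_{b_*}S(\zeta_*)$ and apply Lemma \ref{lem.freeze} with $\varrho=|\Gamma_{b_*}|$. We have $\varrho\le e^{-Rr^2}$ for $|w|>3rR$, and $\|v\|\ge e^{R(\Phi_0(\zeta_*)-C\eps)}$. So the last term in the lemma is negligible, and
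\begin{equation}\label{eq.v}
 \|\Gamma_{b_*}(H^Y(\theta)-\mu)S(\zeta_*)\|\le CR^{-1/2}\|v\|,\qquad \mu=E+(\eta-\eps\partial_\eta g-i\eps\partial_yg)^2\big|_{\zeta_*}.
\end{equation}

Next we commute the window with $H^Y(\theta)$. Let $\xi=w/R-b_*$ and $\xi_*=\eps\nabla\beta(b_*)/\cos2\eps$. Comparing $b_*$ with $b_*+\tau$, where $|\tau|=R^{-1/2}$, gives
\[
 \|\exp(R\cos(2\eps)\,\tau\cdot(\xi-\xi_*))\,v\|\le C\|v\|.
\]
Hence $\|\,|\xi-\xi_*|^jv\|\le CR^{-j/2}\|v\|$ for $j=1,2$. Moreover,
\[
 \Gamma_{b_*}\Delta S(\zeta_*)=\Delta v+2\omega^2\operatorname{div}(\xi v)+(\omega^4|\xi|^2-\omega^2d/R)v.
\]
Therefore, when $\eps$ is so small that $|\xi_*|\le1$,
\begin{equation}\label{eq.weyl}
 \|(H^Y(\theta)-\mu)v\|_{H^{-1}}\le(3|\xi_*|+CR^{-1/2})\|v\|.
\end{equation}

Pairing with $v$, we find $\|\nabla v\|\le\frac12K\|v\|$ for large $R$, with $K$ as in the statement. So the Fourier transform of $v$ has modulus at least $c\|v\|$ at some point $-k_*$ with $|k_*|\le K$. At $q=\zeta_*+\omega b_*+ik_*/\omega$, formula \eqref{eq.BS} gives
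\begin{equation}\label{eq.q}
 e^{-R\Phi_0(q)}|\maB_R(q)|\ge\exp\Big(R\eps\big(b_*\cdot k_*-g(\zeta_*)-C\eps\big)\Big).
\end{equation}
Passing to subsequences, let $R\to\infty$ and then $\eps\to0$, so that $(\zeta_*,b_*,k_*)\to(\zeta,b,k)$. The right-hand side of \eqref{eq.q} is at least $e^{-C\eps R}$, so $\zeta+b+ik\in\Lambda$. Comparing \eqref{eq.q} with \eqref{eq.upper} gives $b\cdot k\le g(\zeta)$.

If $|b|<r$, then $\xi_*=0$ for small $\eps$ and large $R$. The resolvent of $H^Y(\theta)$ is bounded from $H^{-1}$ to $L^2$, so \eqref{eq.weyl} shows that $\mu_\eps=\lim_{R}\mu$ lies in the spectrum of $H^Y(\theta)$. By \eqref{eq.v}, $\mu_\eps\to E+|\eta|^2$ and $\im\mu_\eps/\eps\to-2\eta\cdot\partial_yg(\zeta)$. We conclude by Proposition \ref{prop.known}(b) and Lemma \ref{lem.gap}.
\end{proof}

\begin{definition}
The point $(y_0,\eta_0)$ is \emph{illuminated} if there are $(x_j,\eta_j)\in\dL$ with $x_j\notin Y$, $x_j\to y_0$, $(\eta_j)_Y\to\eta_0$ and $x_j^Y\cdot\eta_j\le0$.
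\end{definition}

We shall use Bony's invariance criterion \cite{Bo}. Let $F$ be a locally closed set and $v$ a Lipschitz vector field. Suppose that $v\cdot\nabla g\le0$ at every point where a smooth function $g$ has a local maximum on $F$. Then an integral curve of $v$ starting in $F$ stays in $F$ for small positive times.

\begin{proposition}\label{prop.local}
\begin{enumerate}[\rm(a)]
\item If $(y_0,\eta_0)$ is not illuminated, then $E+|\eta_0|^2\in\maT_Y$, and $(y_0-t\eta_0,\eta_0)\in\dL$ for small $t\ge0$.
\item We have $|\eta|\le\kappa$ on $\dL$.
\item If $(x_j,\eta_j)\in\dL$, $x_j\to x\ne0$ and $(\eta_j)_{Y(x)}\to\eta$, then $(x,\eta)\in\dL$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop.max} to a large multiple of $-|\zeta-\zeta_0|^2$ and let $r\to0$. Since $\Lambda$ is closed, we find a \emph{lift} $\zeta_0+ik\in\Lambda$ with $k\in Y^\perp$ and $|k|\le K$. It follows that the set $\Lambda_Y=\{y+i\eta:(y,\eta)\in\dL,\ Y(y)=Y\}$ is locally closed.

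(a) Choose $r$ so small that $b\cdot k>0$ whenever $\zeta+b+ik\in\Lambda$ with $\zeta\in D$ and $0<|b|\le2r$. Let $g_0$ be smooth, with $g_0(\zeta_0)=0$ and $g_0<0$ at the other points of $\Lambda_Y\cap D$. Let $g_1\ge0$ be smooth, zero near $\zeta_0$, and at least $L_0+2$ for $|\zeta-\zeta_0|\ge r/2$. Proposition \ref{prop.max}, applied to $g=\gamma g_0-g_1$ with small $\gamma>0$, gives points $(\zeta,b,k)$ with
\[
 0\le b\cdot k\le\gamma g_0(\zeta).
\]
Any limit of these points as $\gamma\to0$ has $b\cdot k=0$, and hence $b=0$. It then has $\zeta\in\Lambda_Y$ and $g_0(\zeta)\ge0$, so $\zeta=\zeta_0$. Thus, for small $\gamma$, we have $|b|<r$ and $g_1=0$ near $\zeta$. This gives $\eta\cdot\partial_yg_0(\zeta)\ge0$ and, in the limit,
\begin{equation}\label{eq.bony}
 \eta_0\cdot\partial_yg_0(\zeta_0)\ge0.
\end{equation}
For the choice $g_0=-|\zeta-\zeta_0|^2$, the points found have $\zeta=\zeta_0$ and $b=0$ exactly. The case of equality in Proposition \ref{prop.max} then gives $E+|\eta_0|^2\in\maT_Y$.

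By subtracting $|\zeta-\zeta_0|^2$ and shrinking $r$, we obtain \eqref{eq.bony} for every smooth $g_0$ with a local maximum on $\Lambda_Y$ at $\zeta_0$. The nearby points of $\Lambda_Y$ are not illuminated either, so the same holds at those points. Bony's criterion for the vector field $-\eta\cdot\partial_y$ finishes the proof of (a).

(b) We use downward induction on $Y$. Suppose $|\eta_0|>\kappa$. A point $(x,\eta)\in\dL$ with $x\in\Omega_Y\setminus Y$ has $|\eta_Y|\le\kappa$, by the induction hypothesis. So $(y_0,\eta_0)$ is not illuminated. Then $0<E+|\eta_0|^2\in\maT_Y$ by (a), which is impossible.

(c) By (b), all points of $\dL$ have lifts with the same constant $K$. A limit point of lifts of the $(x_j,\eta_j)$ lies in $\Lambda$ and is a lift of $(x,\eta)$.
\end{proof}

\subsection{A wave cannot be confined to a plane}\label{ssec.conf}
The following result will exclude a drop of $f$ on the planes.

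\begin{proposition}\label{prop.conf}
If $Y\ne X$, then $\liminf_{x\to y_0,\,x\notin Y}f(x)\le y_0\cdot\eta_0$.
\end{proposition}

\begin{proof}
Suppose not. After shrinking $r$, there is $J>0$ such that $f(x)\ge y_0\cdot\eta_0+5J$ for $x\notin Y$, $|x-y_0|\le4r$, and such that $y\cdot\eta\le y_0\cdot\eta_0+J$ on $D$. Let $g=-L|\zeta-\zeta_0|^2$, with $Lr^2/4=3L_0+J+1$. We choose, in this order, a small $\eps_0$, a large $M$, and $\delta=\min(r/2,\eps_0J/4M)$. Put
\[
 \Phi=\Phi_0-\eps_0g,\qquad\eps=2\eps_0+\vartheta,\qquad|\vartheta|\le\eps_0,\qquad m=M\cos\vartheta.
\]

\emph{Step 1: choice of a maximum.} By Lemma \ref{lem.ind}, \eqref{eq.kernel} and \eqref{eq.Phi}, for large $R$ and uniformly in $\zeta\in D$ and $\vartheta$,
\begin{equation}\label{eq.lateral}
 \|S(\zeta)\|_{L^2(\delta R\le|w|\le rR)}\le e^{R(\Phi_0(\zeta)-2\eps_0J)}.
\end{equation}
Let $\chi(w)=\chi_1(|w|/\delta R)$, where $\chi_1$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
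\[
 u=\chi e^{m|w|}S(\zeta),\qquad \maN(\zeta,\vartheta)=\|\,|w|^{-1/2}u\|^2.
\]
Let $(\zeta_*,\vartheta_*)$ maximize $e^{-2R\Phi}\maN$ over $\zeta\in D$ and $\vartheta=\pm\eps_0$. In \eqref{eq.start}, the region $|w|\ge\delta R$ is negligible, by \eqref{eq.lateral} and the decay of the window. So the maximum is at least $e^{-C\eps_0^2R}$ along a sequence $R\to\infty$. By \eqref{eq.apriori} and the choice of $g$, we have $|\zeta_*-\zeta_0|<r/2$. From now on $\zeta=\zeta_*$ and $\maN_*=\maN(\zeta_*,\vartheta_*)$. By \eqref{eq.lateral}, for all $|\vartheta|\le\eps_0$,
\begin{equation}\label{eq.negl}
 \|e^{M|w|}S\|^2_{L^2(\delta R\le|w|\le2\delta R)}\le e^{-\eps_0JR}\maN_*.
\end{equation}

\emph{Step 2: $\maN$ is almost convex in $\vartheta$.} Put $|w|=e^t$. The restriction of $S$ to the sphere of radius $e^t$ is a holomorphic function of $t-i\vartheta$, with values in $L^2$ of the unit sphere. Multiply it by $\exp\big(Me^{t-i\vartheta}+(d-1)(t-i\vartheta)/2\big)$, and let $U(t,\vartheta)$ be the squared norm of the product. Then $U$ is subharmonic and $\maN=\int\chi^2U\,dt$. Hence
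\[
 \partial_\vartheta^2\maN\ge-\int|\partial_t^2(\chi^2)|\,U\,dt\ge-Ce^{-\eps_0JR}\maN_*.
\]
Since $\maN(\zeta_*,\vartheta_*)\ge\maN(\zeta_*,-\vartheta_*)$, we obtain
\begin{equation}\label{eq.convex}
 \operatorname{sgn}(\vartheta_*)\,\partial_\vartheta\maN(\zeta_*,\vartheta_*)\ge-Ce^{-\eps_0JR}\maN_*.
\end{equation}

\emph{Step 3: the derivative has the opposite sign.} Take $\vartheta=\vartheta_*$. From $\partial_\vartheta S=-iw\cdot\nabla S$ we get
\begin{equation}\label{eq.der}
 \partial_\vartheta\maN=-2M\sin\vartheta\,\|u\|^2+2\mathcal J,\qquad \mathcal J=\im\int\bar u\,\frac w{|w|}\cdot\nabla u\,dw.
\end{equation}
Let $\varrho_1=\chi e^{m|w|}$ and apply Lemma \ref{lem.freeze} with $\varrho=|w|^{-1/2}\varrho_1$. The last term in the lemma is again negligible. Since $|w|\le R$ on the support of $\chi$, Hardy's inequality gives
\[
 \|\varrho_1(H^Y(\theta)-\mu)S\|\le C\maN_*^{1/2}\le C\|u\|_{H^1}.
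\]
Here and below, $C$ is independent of $M$ once $R$ is large. Pairing with $u$, we find
\[
 \Big|\,\|\nabla u\|^2-\|S\nabla\varrho_1\|^2+2i\im\int\bar S\,\nabla\varrho_1\cdot\nabla u\,\Big|\le C\|u\|_{H^1}\|u\|.
\]
By \eqref{eq.negl}, $S\nabla\varrho_1$ differs from $mu\,w/|w|$ by a term of norm $o(1)\|u\|_{H^1}$. The real part therefore gives $\|u\|_{H^1}\le CM\|u\|$, and the imaginary part then gives $|\mathcal J|\le C\|u\|^2$. If $M$ is large, \eqref{eq.der} yields
\[
 \operatorname{sgn}(\vartheta_*)\,\partial_\vartheta\maN\le-\|u\|^2\le-(CM)^{-2}\maN_*.
\]
This contradicts \eqref{eq.convex} as $R\to\infty$.
\end{proof}

\section{Propagation and the proof of the main theorem}\label{sec.prop}

We now assemble the local results. We say that a ray \emph{lies in $\dL$} if $(x(t),\eta(t))\in\dL$ whenever $x(t)\ne0$.

\begin{theorem}\label{thm.prop}
Every point of $\dL$ is the final position and momentum of a ray that starts at the origin and lies in $\dL$.
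\end{theorem}

\begin{proof}
We begin with two observations. First, two rays that meet with the same position and momentum join to form a ray. Second, by Lemma \ref{lem.limit} and Proposition \ref{prop.local}(c), a uniform limit of rays lying in $\dL$ lies in $\dL$. For the same reason, so does the extension of such a ray to an endpoint of its interval. Consequently, if short backward rays in $\dL$ exist from all points of $\dL$ over an open set $O$, then a maximal one can stop in finite time only at the boundary of $O$.

We prove by downward induction on $Y$ that a short backward ray in $\dL$ exists from every $(y_0,\eta_0)\in\dL$ with $Y(y_0)=Y$. If the point is not illuminated, this is Proposition \ref{prop.local}(a). That covers the case $Y=X$.

Suppose that the point is illuminated by a sequence $(x_j,\eta_j)$. By the induction hypothesis, there are maximal backward rays from these points over $\Omega_Y\setminus Y$. They end at $t=0$, say. Along each of them, $|x^Y|^2$ is convex and has a nonpositive derivative at $t=0$, by Lemma \ref{lem.virial}. So $|x^Y(t)|\ge|x_j^Y|>0$ for $t\le0$, and the ray cannot reach $Y$ before it leaves $\Omega_Y$. Since the speeds are at most $\kappa$, for large $j$ all these rays exist on a common interval $[-\delta,0]$. A subsequence converges uniformly, and its limit is the required ray.

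Finally, take a maximal backward ray in $\dL$ over $X\setminus\{0\}$. By Lemma \ref{lem.out}, $x\cdot\eta\ge c_0|x|$ along it, so $|\eta|\ge c_0$. By Lemma \ref{lem.virial} with $Y=\{0\}$, the positive quantity $x\cdot\eta$ has derivative $|\eta|^2\ge c_0^2$. So the ray has finite duration, and it must start at the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $x\ne0$ and $f(x)<\infty$. Let $x_j$ minimize $f+j|\cdot-x|^2$. Then $x_j\to x$ and $f(x_j)\to f(x)$, and $f$ has a proximal subgradient at $x_j$. By Proposition \ref{prop.sub}, there is $(x_j,\eta_j)\in\dL$ with $x_j\cdot\eta_j=f(x_j)$. Proposition \ref{prop.local}(b) and (c) give a limit
\begin{equation}\label{eq.attain}
 (x,\eta)\in\dL,\qquad x\cdot\eta=f(x).
\end{equation}

(i) Proposition \ref{prop.conf} and \eqref{eq.attain} show, by downward induction on $Y(x)$, that
\begin{equation}\label{eq.liminf}
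 \liminf_{x'\to x,\ x'\text{ regular}}f(x')\le f(x),\qquad x\neq0.
\end{equation}
As $f$ is finite at some $x\neq0$, it is finite at some regular point. At regular points, all proximal subgradients have length at most $\kappa$, by Propositions \ref{prop.sub} and \ref{prop.local}(b). A lower semicontinuous function on a ball that is not identically $+\infty$ and has this property is finite and $\kappa$-Lipschitz there \cite[Section 1.7]{CLSW}. The planes other than $X$ have codimension at least three. So the regular set is connected, and every segment is a limit of segments of regular points. Hence $f$ is $\kappa$-Lipschitz on the regular set. By \eqref{eq.liminf} and lower semicontinuity, $f$ coincides on $X\setminus\{0\}$ with its continuous extension from that set. By homogeneity, this is also true at $0$.

(ii) By (i), \eqref{eq.attain} holds for every $x\ne0$. Take the ray of Theorem \ref{thm.prop} that ends at $(x,\eta)$. It is polygonal by Lemma \ref{lem.poly}. Let $p_j$ be its vertices and $\eta_j$ its velocities, and put $\lambda_j=E+|\eta_j|^2>E$. Conditions (R2) and (R1) give $\lambda_j\in\maT_{Y_j}$ and the conservation law. By Lemma \ref{lem.virial},
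\[
 f(x)=x\cdot\eta=\int|\eta(t)|^2dt=\sum_j|\eta_j|\,|p_j-p_{j-1}|.\qedhere
\]
\end{proof}

\begin{remark}
The theorem does not say which ray occurs. That depends on $\psi$, for instance through its symmetry. The definition \eqref{eq.f} involves an upper limit, so the lower bounds obtained hold along sequences of radii. The assumption that $E$ is not a threshold enters only through parts (c) and (d) of Proposition \ref{prop.known}. Thus the theorem also holds for any threshold eigenfunction with these two properties, provided that an energy $\lambda_j=E$ is still excluded by $|\eta|\ge c_0$, as it is in the proof above.
\end{remark}

\section{Applications to the $N$-body problem}

In this section, the \emph{ray of $x$} means a ray as in the proof of Theorem \ref{thm.main}(ii). It lies in $\dL$, so $f(x(t))\le x(t)\cdot\eta(t)$ along it, with equality at the end.

\subsection{Lower bounds in cones and the eikonal equation}

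\begin{corollary}
If $a>\sqrt{-E}$, then $e^{a|x|}\psi$ is not square integrable in any nonempty open cone. For regular $x$,
\[
 f(x)=\min\{f(y)+\kappa|x-y|:\ y\text{ not regular}\},
\]
and $|\nabla f(x)|=\kappa$ if $f$ is differentiable at $x$.
\end{corollary}

\begin{proof}
The first assertion follows from $f(x)\le\kappa|x|$. Let $y$ be the last nonregular point on the ray of $x$. After $y$ the ray is straight and has speed $\kappa$. So $f(y)\le f(x)-\kappa|x-y|$. By Theorem \ref{thm.main}(i), equality holds, $y$ is a minimizer, and $f$ has slope $\kappa$ along the segment from $y$ to $x$.
\end{proof}

\subsection{The algebraic form of the decay rate}
An \emph{itinerary} $\iota$ consists of planes $Z_1,\dots,Z_{k-1}$ and of energies $\lambda_1,\dots,\lambda_k\in\maT_{\{0\}}$ larger than $E$. There are countably many itineraries. Each defines a convex, semialgebraic function
\[
 L_\iota(x)=\min\Big\{\sum_{j=1}^k\sqrt{\lambda_j-E}\,|p_j'-p_{j-1}'|:\ p_0'=0,\ p_k'=x,\ p_j'\in Z_j\Big\}.
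\]

\begin{corollary}
For every $x$ there is an itinerary with $f(x)=L_\iota(x)$. Every point of an open dense subset of $X$ has a neighborhood on which $f$ equals a single $L_\iota$.
\end{corollary}

\begin{proof}
Take $Z_j=Y(p_j)$ in Theorem \ref{thm.main}. For any $p_j'\in Z_j$, the conservation law gives
\[
 \sum_j|\eta_j|\,|p_j'-p_{j-1}'|\ge\sum_j\eta_j\cdot(p_j'-p_{j-1}')=\eta_k\cdot x,
\]
with equality for $p_j'=p_j$. Hence $f(x)=L_\iota(x)$. The second assertion is Baire's theorem for the closed sets $\{f=L_\iota\}$.
\end{proof}

\subsection{The directions of slowest decay}
Let $\alpha=\min_{|x|=1}f(x)$. The next result locates the directions in which the rate of Froese and Herbst is attained.

\begin{corollary}\label{cor.slow}
The set $\{x:f(x)=\alpha|x|\}$ is a union of planes. Each plane $Y\ne\{0\}$ contained in it satisfies $E+\alpha^2\in\maT_Y$.
\end{corollary}

\begin{proof}
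Along the ray of a point $x$, the radial speed $\nu=x(t)\cdot\eta(t)/|x(t)|$ is at least $\alpha$ and ends at $f(x)/|x|$. By \eqref{eq.rho}, it satisfies $|x(t)|\,\nu'=|\eta|^2-\nu^2\ge0$.

Let $f(y)=\alpha|y|>0$ and $Y=Y(y)$. On the ray of $y$ we have $\nu=\alpha$ throughout. So that ray is radial with speed $\alpha$, and $E+\alpha^2\in\maT_Y$.

Choose $c>0$ such that $\maT_{\{0\}}-E$ misses $(\alpha^2,\alpha^2+2c)$. Let $x\in Y$ be close to $y$, so that $f(x)/|x|$ is close to $\alpha$. Parametrize the ray of $x$ by $[0,T]$, and let $t_1$ be the last time with $\nu=\alpha$, or $t_1=0$ if there is none. For $t>t_1$ we have $|\eta|^2-\nu^2\ge c$, and so $\nu'\ge c/|x|$. Hence $T-t_1\to0$ as $x\to y$, whereas $T\ge|x|/\kappa$. Thus the ray lies in $\Omega_Y$ on an interval $[t_2,T]$ with $0<t_2<t_1$, and it is radial on $[0,t_1]$. The convex function $|x^Y(t)|^2$ on $[t_2,T]$ is nondecreasing at first and vanishes at $T$, so it vanishes identically. By (R1), the ray has no break on $[t_2,T]$. Therefore $f(x)=\alpha|x|$.

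So $\{f=\alpha|\cdot|\}$ is open and closed in $Y\cap\Omega_Y$. The latter set is connected and dense in $Y$, because the smaller planes have codimension at least three in $Y$. Hence $f=\alpha|\cdot|$ on $Y$.
\end{proof}

\subsection{Two-electron atoms}
For two electrons the preceding results leave only one discrete parameter free.

\begin{corollary}
Let $\psi$ be a symmetric or antisymmetric eigenfunction of
\[
 H=-\Delta_{x_1}-\Delta_{x_2}-\frac Z{|x_1|}-\frac Z{|x_2|}+\frac1{|x_1-x_2|},\qquad Z>0,
\]
whose eigenvalue $E$ is not a threshold. Then there is $n\in\{1,2,\dots,\infty\}$ with $\beta=Z/2n<\kappa$ such that, with $\alpha=\sqrt{\kappa^2-\beta^2}$, $r_>=\max_j|x_j|$ and $r_<=\min_j|x_j|$,
\[
 f(x_1,x_2)=\begin{cases}\alpha r_>+\beta r_<&\text{if }\alpha r_<\le\beta r_>,\\ \kappa\,(r_>^2+r_<^2)^{1/2}&\text{otherwise.}\end{cases}
\]
\end{corollary}

\begin{proof}
Let $\alpha=\min_{|x|=1}f$. If $\alpha=\kappa$, then $f=\kappa|x|$, and we take $n=\infty$. Suppose $\alpha<\kappa$. For $Y=X$ and for $Y=\{x_1=x_2\}$ we have $\maT_Y=\{0\}$. So Corollary \ref{cor.slow} and the symmetry of $\psi$ show that $f=\alpha|\cdot|$ on both planes $\{x_j=0\}$, and that $E+\alpha^2=-Z^2/4n^2$ for some $n$.

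Let $f_0(x)$ be the minimum of $\alpha|y|+\kappa|x-y|$ over the points $y$ of these two planes. Then $f\le f_0$ by Theorem \ref{thm.main}(i). The function $f_0$ is $\kappa$-Lipschitz and equals $\alpha|\cdot|$ on the two planes. A segment of the ray of $x$ has speed at least $\alpha$, and it has speed $\kappa$ unless it lies in one of the two planes. So the increase of $f_0$ along each segment is at most the corresponding term of \eqref{eq.main}. Hence $f_0\le f$. Computing the minimum that defines $f_0$ gives the stated formula.
\end{proof}

\end{document}
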